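\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem*{bigtheo}{Theorem}
\newtheorem*{bigcoro}{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Herm}{\operatorname{Herm}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}

\title{Critical values of Artin twists of Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

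\begin{document}

\begin{abstract}
We prove an algebraicity theorem for the critical values, to the right of the centre, of a Hilbert newform twisted by an arbitrary Artin representation. Over $\Q$ it is Deligne's conjecture for these values. The proof continues the modularity of base change series from totally real fields to all number fields.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Shimura (\cite{Sh1}, \cite{Sh2}) proved that the critical values of a Hilbert newform $f$, twisted by characters of finite order, are algebraic multiples of finitely many periods. Deligne's conjecture (\cite{De2}) predicts that the same periods govern the twist of $f$ by any Artin representation $\rho$. This has been checked for special $\rho$, whose twisted $L$-function can be reached by modular forms over totally real fields. Shimura's work on Rankin products covers the representations attached to forms of weight one, and Bouganis and Dokchitser (\cite{B-D}) treated elliptic curves in false Tate curve towers. For forms with complex multiplication the question concerns Hecke characters, for which we refer to Kufner (\cite{Ku}).

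By Brauer's theorem, the general case leads one to ask whether the Fourier series built from $f$ over an arbitrary number field $K$ is a modular form. When $K$ is totally real, $p$-adic methods answer questions of this kind. One has modularity lifting theorems (\cite{BLGGT}) and classicality theorems, such as those of Bijakowski (\cite{Bi}) and, recently, Jiang (\cite{Ji}). They led to base change from $\Q$ to totally real fields (Dieulefait, \cite{Die}) and to the odd two-dimensional Artin conjecture over such fields (Pilloni--Stroh, \cite{P-S}). These methods depend on Shimura varieties, which a general $K$ does not have. From the method of analytic continuation used in \cite{Bi} we keep only the plan: a property known on a small region is spread by operators that preserve the series. Our region is the set of polynomials whose roots are all real.

Let $F$ be a totally real field of degree $d$. Let $f$ be a Hilbert newform over $F$ without complex multiplication, whose weights $k_\sigma\geq 2$ all have the same parity. Put $k=\max k_\sigma$, and normalise $L(s,f)$ so that its centre is $k/2$. The critical integers are those with $|2m-k|<\min k_\sigma$. We say that a quantity $A(f,\rho)$ is \emph{equivariant} if $\alpha(A(f,\rho))=A({}^\alpha f,{}^\alpha\rho)$ for all $\alpha\in\operatorname{Aut}(\C)$. It then lies in the number field generated by the Hecke eigenvalues of $f$ and the character values of $\rho$. Shimura's periods $u(f,\epsilon)$, for $\epsilon\in\{\pm1\}^d$, are such that
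$$\frac{L(m,f\otimes\chi)}{(2\pi i)^{dm}\,\g(\chi)\,u(f,(-1)^m\chi_\infty)}$$
is equivariant. Here $m$ is critical, $\chi$ is a character of finite order, $\chi_\infty$ is its vector of signs and $\g(\chi)$ is its Gauss sum. Our result is the following.

\begin{bigtheo}
Let $\rho$ be any Artin representation of $\operatorname{Gal}(\overline F/F)$, of dimension $n$. Choose $\epsilon_1,\dots,\epsilon_n\in\{\pm1\}^d$ such that complex conjugation at $\sigma$ has eigenvalues $\epsilon_{1,\sigma},\dots,\epsilon_{n,\sigma}$. Then $L(s,f\otimes\rho)$ is meromorphic on $\C$. For every critical integer $m>k/2$, the number
$$\frac{L(m,f\otimes\rho)}{(2\pi i)^{dmn}\,\g(\det\rho)\,\prod_{j=1}^n u(f,(-1)^m\epsilon_j)}$$
is algebraic, nonzero and equivariant.
\end{bigtheo}

Such integers $m$ exist as soon as all the weights are at least $3$. For $F=\Q$ the denominator is Deligne's period of the motive $M(f)(m)\otimes\rho$, so the theorem is his conjecture for these values. At the centre our results are partial, because the factors in Brauer's formula may vanish. They include the following case of the rationality predicted by Birch and Swinnerton-Dyer, in which the Galois group is arbitrary.

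\begin{bigcoro}
Let $E/\Q$ be an elliptic curve without complex multiplication, with real and imaginary periods $\Omega_+$ and $\Omega_-$. Let $L$ be a Galois extension of an imaginary abelian field, or a totally real Galois extension of $\Q$. If $L$ has signature $(r_1,r_2)$ and discriminant $d_L$, then
$$\frac{\sqrt{|d_L|}\;L(E/L,1)}{\Omega_+^{r_1+r_2}\,|\Omega_-|^{r_2}}\in\Q.$$
\end{bigcoro}

We do not treat the central value of a general twist. We do not identify the ramified components of the base change either, so we do not deduce the functional equation of $L(s,f\otimes\rho)$.

The text is arranged as follows. Section \ref{forms} recalls the totally real case and gives a criterion for a Fourier series to be modular. In Section \ref{series} we gather the series of all extensions of a given degree into one sum of orbital integrals. The space on which they live is due to Jacquet and Rallis (\cite{J-R}), and the inductive use of its partial Fourier transforms comes from W.~Zhang (\cite{Zh}) and Beuzart-Plessis (\cite{BP}). We weight these integrals by an adelic character which is not automorphic. Section \ref{classicality} constructs the base change to arbitrary extensions, and Section \ref{values} compares the periods.

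\section{Hilbert modular forms and base change}\label{forms}

\subsection{Notation}

Let $\A$ be the adele ring of $F$, and $\psi$ the standard character of $\A/F$, equal to $e^{2\pi ix}$ at the real places. On a finite étale $F$-algebra we use $\psi\circ\Tr$. We write $v$ for places of $F$, $u$ for places of an extension, and
$$\w=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad n(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix}.$$

Let $\pi$ be the unitary cuspidal representation generated by $f$, and $\omega$ its central character. It is tempered at every place (\cite{Bl}). Since $f$ has no complex multiplication, its Galois representations $r_\lambda$ are irreducible on every open subgroup. For a finite extension $K/F$, let $\pi_K=\otimes_u\pi_{K,u}$ be the product of the local base changes.

\begin{defi}
A \emph{base change} of $\pi$ to $K$ is a cuspidal representation $\Pi$ of $\GL_2(\A_K)$ with $\Pi_u\simeq\pi_{K,u}$ at all infinite places and at almost all finite places.
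\end{defi}

\subsection{Totally real extensions}

The next statement is a form of Taylor's potential modularity (\cite{Ta}).

\begin{prop}\label{real}
There is a finite totally real Galois extension $F'/F$ with the following property. If $F\subset F_0\subset F'$ and $F'/F_0$ is solvable, then $\pi_K$ is cuspidal automorphic for every finite totally real extension $K/F_0$. If $F=\Q$, one can take $F'=\Q$.
\end{prop}

\begin{proof}
The last assertion is the base change theorem of \cite{Die}. In general, choose $\lambda$ above a large prime $\ell$ that splits in the field of coefficients. Then $r_\lambda$ is Fontaine--Laffaille, and the image of $\bar r_\lambda$ lies between $\SL_2(\mathbb F_\ell)$ and $\GL_2(\mathbb F_\ell)$ (\cite{Dim}). Over a totally real abelian extension of $F$, the determinant of $\bar r_\lambda$ is cyclotomic. Fix an elliptic curve $E_0/\Q$ with surjective representation modulo $5$.

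Consider the curve classifying elliptic curves $E$ with symplectic isomorphisms $E[\ell]\simeq\bar r_\lambda$ and $E[5]\simeq E_0[5]$. It is geometrically connected and has points at every real place. By Moret-Bailly's theorem (\cite[Proposition 3.1.1]{BLGGT}), it has a point $E$ over a totally real Galois extension $F'/F$, with potentially good ordinary reduction above $\ell$.

Let $K\supset F'$ be totally real. Its Galois group contains all complex conjugations, and these generate a noncentral normal subgroup of each residual image. So the two images still contain $\SL_2$ over $K$, and over every abelian extension of $K$. Hence $E/K$ is modular by \cite[Theorem 3]{FLS}. Both $r_\lambda$ and the $\ell$-adic Tate module of $E$ are potentially diagonalizable (\cite[Lemma 1.4.3]{BLGGT}). Therefore $r_\lambda$ is automorphic over a CM quadratic extension of $K$, by \cite[Theorem 4.2.1]{BLGGT}.

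For a totally real $K\supset F_0$, apply this to $KF'$. We conclude by solvable descent (\cite[Lemma 2.2.2]{BLGGT}) and local-global compatibility.
\end{proof}

\subsection{Fourier series}\label{fourier}

Fix a nonempty finite set $S$ of finite places of $F$, outside which $\pi$ is unramified. Put $E_v=\C$ if $v$ is real, and $E_v=F_v\times F_v$ if $v$ is finite. For $v\notin S$, the representation $\pi_v$ is attached to a unitary character $\mu_v$ of $E_v^\times$. For $v\in S$ we put $\mu_v=(1,\omega_v)$. Let $\pi'_v$ be the representation attached to $\mu_v$. Thus $\pi'=\otimes\pi'_v$ has central character $\omega$ and agrees with $\pi$ outside $S$.

Let $K$ be a finite étale $F$-algebra. We realise the smooth vectors of $\pi'_K$ in the Kirillov model, as functions on $\A_K^\times$, and we set
$$U(\xi)=\sum_{y\in K^\times}\xi(y).$$
This continuous functional is invariant under the upper triangular matrices of $\GL_2(K)$. The usual estimates for Whittaker functions show that $g\mapsto U(g\xi)$ has moderate growth (see \cite{C-PS}). For a cuspidal representation, the same formula gives the value of a cusp form at $1$, and is therefore invariant under $\w$.

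We need a variant of the converse theorem that uses very few vectors. Let $\Sigma$ be the set of places of $K$ that are infinite or lie above $S$. A principal congruence subgroup of $\GL_2(K_S)$ is always assumed to have positive level at each place.

\begin{prop}\label{converse}
Let $K$ be a field and $\xi_\Sigma=\xi_\infty\otimes\xi_S$ a nonzero vector of $\pi'_{K,\Sigma}$. Let $\mathcal U\subset\SL_2(K_\infty)$ be open and nonempty. Suppose that $U(\w\xi)=U(\xi)$ for all $\xi=g\xi_\Sigma\otimes\xi^\Sigma$, with $g\in\mathcal U$ and $\xi^\Sigma$ arbitrary. Then $\pi$ has a base change $\Pi$ to $K$, equal to $\pi_K$ outside $S$. If a principal congruence subgroup $J$ fixes $\xi_S$, then $\Pi_S^J\neq0$.
\end{prop}

\begin{proof}
After translating $\xi_\Sigma$, we may assume that $1\in\mathcal U$. For $z=\gamma^{-1}\infty\in\mathbb P^1(K)$, with $\gamma\in\GL_2(K)$, put $U_z(\xi)=U(\gamma\xi)$. Then $U_{\gamma z}(\gamma\xi)=U_z(\xi)$.

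Let $T$ be the diagonal torus. The difference $U_\infty-U_0$ is invariant under $T(K)$, which is dense in $T(K_\Sigma)$. It therefore vanishes on $g\xi_\Sigma\otimes\xi^\Sigma$ whenever $g\in T(K_\Sigma)\,\mathcal U J$. This set contains all $g$ such that $(g^{-1}\infty,g^{-1}0)\in N_\infty\times N_0$, for suitable $J$-stable open neighbourhoods $N_\infty$ and $N_0$ of $\infty$ and $0$ in $\mathbb P^1(K_\Sigma)$.

Let $\xi=\xi_\Sigma\otimes\xi^\Sigma$ and $g\in\GL_2(\A_K)$. Since $\GL_2(K)$ is doubly transitive on $\mathbb P^1(K)$, we get
$$U_z(g\xi)=U_{z'}(g\xi)\qquad\text{for rational }z\in g_\Sigma N_\infty,\ z'\in g_\Sigma N_0.$$
Such points exist by weak approximation. So $\varphi(g)=U_z(g\xi)$ does not depend on the choice of $z\in g_\Sigma N_\infty$.

The function $\varphi$ is left invariant under $\GL_2(K)$ and right invariant under $J$. Locally in $g$ one can keep $z$ fixed, so $\varphi$ is smooth and has the central and infinitesimal characters of $\pi_K$. It has moderate growth. Indeed, modulo the centre, a point of a Siegel set is $\operatorname{diag}(t,1)_\infty\, g_0$, with $t\geq1$ and $g_0$ in a compact set. One can then take $z$ of size $O(t)$ in a fixed fractional ideal.

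The map $\xi^\Sigma\mapsto\varphi$ is equivariant outside $\Sigma$. It is nonzero, because $\varphi(1)=U(\xi)$ and shrinking the support of $\xi^\Sigma$ isolates any given term of this series. After projection to an archimedean type, we obtain an automorphic representation $\Pi$. It has a $J$-fixed vector, the right components outside $\Sigma$, and the right infinitesimal character.

If $\Pi$ were not cuspidal, it would come from two Hecke characters. Up to the normalising power of the norm these would be algebraic, and $r_\lambda$ would be reducible over $K$. So $\Pi$ is cuspidal. At an infinite place, $\pi_{K,u}$ is the only generic unitary representation with its infinitesimal character, which ends the proof.
\end{proof}

\section{Orbital series}\label{series}

\subsection{Definition}

Let $n\geq0$. We consider the hermitian spaces $V=E_v^n$ with form $\langle b,b'\rangle=b'^*hb$. Here $h=1$ if $v$ is finite, and $h=\operatorname{diag}(1_p,-1_q)$ with $p+q=n$ if $v$ is real. Let $\Herm(V)$ be the space of self-adjoint endomorphisms, and put
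$$\XX_{n,v}=\coprod_V\Herm(V)\times V.$$
At a finite place this is the space of triples $(\theta,b,c)$ formed by a matrix, a column and a row over $F_v$, and $\mathrm U(V)=\GL_n(F_v)$.

To $X=(\theta,b)$ we attach the matrix $B(X)=(b,\theta b,\dots,\theta^{n-1}b)$ and the function
$$R_X(x)=\langle(x-\theta)^{-1}b,b\rangle\in F_v(x).$$
We call $X$ \emph{regular} if $B(X)$ is invertible. Let $\RR_n$ be the set of rational functions of degree $n$ that vanish at infinity. The Gram matrix $H=B(X)^*hB(X)$ is the Hankel matrix of $R_X$. Hence $X$ is regular if and only if $R_X\in\RR_n(F_v)$, and the denominator of $R_X$ is then the characteristic polynomial of $\theta$. In the basis $B(X)$, both the form and $\theta$ are determined by $R_X$. So each $R\in\RR_n(F_v)$ comes from exactly one space $V$ and one orbit of $\mathrm U(V)$, and this orbit is free.

Put $\nu_v(X)=\mu_v(\det B(X))\,|\det H|_v^{1/2}$. Fix Haar measures on the groups $\mathrm U(V)$, giving volume $1$ to the integral points at finite places. For a Schwartz function $\phi\in\Sch(\XX_{n,v})$, define
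$$O_\phi(R_X)=\int_{\mathrm U(V)}\phi(gX)\,\nu_v(gX)\,dg.$$
We use the same notation on the restricted product $\XX_{n,\A}$.

\begin{defi}
For $\phi\in\Sch(\XX_{n,\A})$ we put
$$\Theta_n(\phi)=\sum_{R\in\RR_n(F)}O_\phi(R).$$
For a monic polynomial $Q$ of degree $n$, let $\Theta_Q(\phi)$ be the sum over those $R$ with denominator $Q$.
\end{defi}

\begin{lemm}\label{conv}
The sum and the integrals defining $\Theta_n(\phi)$ converge absolutely.
\end{lemm}

\begin{proof}
On the adelic orbit of a rational $R$ we have $|\nu|=1$, by the product formula. Let $\|\cdot\|$ denote the usual adelic norms, and let $A$ denote constants depending only on $n$ and $F$. The function $R$ is determined by the numbers $\langle\theta^jb,b\rangle\in F$ for $j<2n$. So $O(t^A)$ orbits meet the set $\|X\|\leq t$.

Suppose that $X$ and $gX$ both lie in this set. Then $g=B(gX)H^{-1}B(X)^*h$, where $H\in\GL_n(F)$ has height $O(t^A)$. Thus $\|g\|=O(t^A)$, and the volume of the set of such $g$ is polynomial in $t$. As $\phi$ decreases faster than any power of $\|X\|$, the lemma follows.
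\end{proof}

We define two partial Fourier transforms, using self-dual measures:
\begin{align*}
\w\phi(\theta,b)&=\gamma_V\int_V\phi(\theta,b')\,\psi(\langle b,b'\rangle+\langle b',b\rangle)\,db',\\
\FF\phi(\theta,b)&=\kappa_V\int_{\Herm(V)}\phi(\theta',b)\,\psi(\operatorname{tr}\theta\theta')\,d\theta'.
\end{align*}
At finite places $\gamma_V=\kappa_V=1$. In signature $(p,q)$ we take $\gamma_V=i^{p-q}$ and $\kappa_V=i^{((p-q)^2-n)/2}$. The operators $\w$ and $\FF$ commute, since they act on different variables. They generate a finite group.

\subsection{Properties}

Let $Q\in F_v[x]$ be monic and separable of degree $n$. Put $K_v=F_v[x]/Q$, and let $\vartheta$ be the class of $x$. The elements of $\RR_n(F_v)$ with denominator $Q$ are the functions
$$R_y(x)=\Tr_{K_v/F_v}\frac{y}{x-\vartheta},\qquad y\in K_v^\times.$$
Let $Z_Q\subset\XX_{n,v}$ be the set where $\theta$ has characteristic polynomial $Q$. For each such $\theta$, the space $V$ is a $K_v$-module. The group $\SL_2(K_v)$ acts on $\Sch(Z_Q)$ by the Weil representation in the variable $b$. The matrix $n(a)$ multiplies by $\psi(\langle ab,b\rangle)$, and $\w$ acts by the operator above. Put $\xi_\phi(y)=O_\phi(R_y)$.

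\begin{prop}\label{weil}
The map $\phi\mapsto\xi_\phi$ is a continuous $\SL_2(K_v)$-equivariant map from $\Sch(Z_Q)$ to the Kirillov model of $\pi'_{K,v}$. It is surjective if $v$ is finite. For a separable $Q\in F[x]$ and an adelic $\phi$, we have
$$\Theta_Q(\phi)=U(\xi_\phi),\qquad\Theta_Q(\w\phi)=U(\w\xi_\phi).$$
\end{prop}

\begin{proof}
Fix $\theta$. Then $V$ is a hermitian line over $M=K_v\otimes E_v$. Its $K_v$-valued norm $N$ is defined by $\Tr(aN(b))=\langle ab,b\rangle$ for $a\in K_v$, and $R_{(\theta,b)}=R_{N(b)}$. The stabiliser of $\theta$ in $\mathrm U(V)$ is the norm one group $M^1$. For $\beta\in M^\times$ we have
$$\nu_v(\theta,\beta b)=\mu_v(N_{M/E_v}\beta)\,|\beta|_M^{1/2}\,\nu_v(\theta,b).$$
The integral of $\phi\nu_v$ over the orbits of $M^1$ is therefore the standard map from the Weil representation to the Kirillov model of the representation attached to $\mu_v\circ N_{M/E_v}$ (\cite[\S\S1, 3, 5, 6]{J-L}). That representation is $\pi'_{K,v}$. It is irreducible because $\mu_v$ is unitary.

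It remains to integrate over finitely many closed orbits of $\theta$. At a finite place the integrand has compact support. At a real place, every point of the orbit is $g\theta g^{-1}$ for some $g$ of polynomially bounded norm, so the integral converges in the space of smooth vectors.

At a finite place the image is nonzero. It is stable under $\SL_2(K_v)$, and under the translations of $K_v^\times$, which come from $(b,c)\mapsto(yb,c)$. So it is the whole model. At almost all places, the characteristic function of the integral points gives the normalised spherical vector. The global formulas follow.
\end{proof}

\subsection{Decomposition of the series}

Let $n\geq1$, and let $b\in V$ have norm $t=\langle b,b\rangle\neq0$. Give $V'=b^\perp$ the form $t^{-1}\langle\ ,\ \rangle$. For $\theta\in\Herm(V)$, write $\theta b=sb+b'$ with $b'\in V'$, and let $\theta'$ be the compression of $\theta$ to $V'$. This gives
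$$\Herm(V)=\Herm(V')\oplus V'\oplus F_v,\qquad\operatorname{tr}\theta^2=\operatorname{tr}\theta'^2+2\langle b',b'\rangle_{V'}+s^2.$$
Identify $V'$ with a standard space, and let $\phi_{b,s}\in\Sch(\XX_{n-1,v})$ be the function $(\theta',b')\mapsto\phi(\theta,b)$. We call it a \emph{slice} of $\phi$. It is well defined up to the action of $\mathrm U(V')$.

\begin{prop}\label{descent}
Suppose that $\phi\in\Sch(\XX_{n,\A})$ vanishes on the set $\langle b,b\rangle_v=0$, for some place $v$. Then
$$\Theta_n(\phi)=\sum_{t\in F^\times}\int_{\langle b,b\rangle=t}\Theta_{n-1}(\Phi_b)\,d\lambda_t(b),\qquad\Phi_b=\sum_{s\in F}\phi_{b,s},$$
for complex Radon measures $\lambda_t$ that do not depend on $\phi$. Replacing $\phi$ by $\FF\phi$ replaces $\Phi_b$ by $\FF\w\Phi_b$.
\end{prop}

\begin{proof}
Put $X'=(\theta',b')$. The Schur complement formula reads
$$R_X(x)=\frac{t}{x-s-R_{X'}(x)}.$$
It identifies the elements of $\RR_n(F)$ having $t\neq0$ with $F^\times\times F\times\RR_{n-1}(F)$. The stabiliser of $b$ is $\mathrm U(V')$. By column operations, $\det B(X)$ is the product of $\det B(X')$ and a factor depending only on $b$ and the chosen basis of $V'$. The same then holds for $\nu$. The first formula follows from Fubini's theorem, which applies by Lemma \ref{conv}.

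By the formula for $\operatorname{tr}\theta^2$, the Fourier transform in $\theta$ is the product of the transforms in $\theta'$, $b'$ and $s$. At a real place, if $V'$ has signature $(p',q')$, then $(p-q)^2=(p'-q'+1)^2$. Hence $\kappa_V=\kappa_{V'}\gamma_{V'}$. Poisson summation in $s$ gives the second assertion.
\end{proof}

\subsection{Admissible functions}

At the places of $S$ we use functions that remove all degenerate terms and do not distinguish $\pi$ from $\pi'$. Fix $v\in S$, a uniformiser $\varpi$ and an integer $r\geq1$.

\begin{defi}
Every function on the point $\XX_{0,v}$ is $r$-admissible. For $n\geq1$, a function in $\Sch(\XX_{n,v})$ is \emph{$r$-admissible} if each of its transforms $\phi$ under the group $\langle\w,\FF\rangle$ has the following properties.
\begin{enumerate}
\item On the support of $\phi$, the point $(\theta,b,c)$ is regular, the eigenvalues of $\theta$ are distinct, and $cb\neq0$.
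\item If $\theta$ has distinct eigenvalues and $M$ is a field factor of $F_v[\theta]$, then $\int_{1+\varpi^rO_M}\phi(\theta,zb,c)\,dz=0$ for all $b$ and $c$.
\item Every slice of $\phi$ is $r$-admissible.
\end{enumerate}
An adelic function is $r$-admissible if it is a finite sum of functions $\phi^S\otimes\bigotimes_{v\in S}\phi_v$ with all the $\phi_v$ $r$-admissible.
\end{defi}

The local admissible functions form a vector space stable under $\w$, $\FF$ and $\GL_n(F_v)$.

\begin{prop}\label{exist}
Let $K_v$ be an étale $F_v$-algebra of degree $n$. There are an $r$-admissible $\phi$ and an $R\in\RR_n(F_v)$, whose denominator defines $K_v$, such that $O_\phi(R)\neq0$.
\end{prop}

\begin{proof}
\emph{A Zariski open set.} Regard the space $\XX_n$ of triples as a variety, with the pairing $X\cdot Y=\operatorname{tr}\theta\tau+c\beta+\eta b$ between $X=(\theta,b,c)$ and $Y=(\tau,\beta,\eta)$. On pairs $(X,Y)$, let $\FF$ act by $(\theta,\tau)\mapsto(-\tau,\theta)$, and let $\w$ act by $(b,c,\beta,\eta)\mapsto(-\beta,-\eta,b,c)$. The covector $Y$ is conormal to the orbit of $X$ exactly on the variety
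$$\mathcal M_n:\qquad[\theta,\tau]+b\eta-\beta c=0,$$
which is stable under $\FF$ and $\w$.

This variety is irreducible by \cite[Theorem 1.2]{CB}. Indeed, it is the zero fibre of the moment map for the quiver with two arrows between two vertices and a loop at the second, in dimension $(1,n)$. The function $p$ of that theorem is $p(1,j)=2j$ and $p(0,j)=1$. It is strictly smaller in total on every proper decomposition of $(1,n)$, as required.

If $cb\neq0$, decomposing $\theta$ and $\tau$ with respect to $(b,c)$ gives a pair in $\XX_{n-1}^2$, up to $\GL_{n-1}$. Every point of $\mathcal M_{n-1}$ arises in this way from a point of $\mathcal M_n$. To see this, assemble it into matrices $\theta$ and $\tau$, and take for $b$ and $c$ the last basis vectors. Then $[\theta,\tau]$ vanishes outside its last row and column, so it has the form $\beta c-b\eta$.

We now define $\GL_n$-stable open sets $\mathcal O_n\subset\XX_n^2$, starting with a point for $n=0$. A pair lies in $\mathcal O_n$ if each of its transforms $(X,Y)$ under $\langle\w,\FF\rangle$ has $X$ as in (1), and decomposes to a pair in $\mathcal O_{n-1}$. By induction and irreducibility, $\mathcal O_n\cap\mathcal M_n$ is dense in $\mathcal M_n$.

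\emph{Construction of admissible functions.} Let $\Lambda$ be the lattice of integral points, $C\subset\mathcal O_n(F_v)$ a compact set and $N\geq0$. Consider the functions
\begin{equation}\label{packet}
\phi(X)=\psi(\lambda X\cdot Y_0)\,\phi_0(X-\lambda X_0),
\end{equation}
where $\lambda\in F_v^\times$, $(X_0,Y_0)\in C$, and $\phi_0$ is a function on $\varpi^{-N}\Lambda/\varpi^N\Lambda$. We claim that they are $r$-admissible once $|\lambda|$ is large in terms of $C$, $N$ and $r$.

Their transforms under $\w$ and $\FF$ have the same shape, with $(X_0,Y_0)$ replaced by its transform. So it is enough to check (1)--(3) for $\phi$. Property (1) holds because $X/\lambda$ is close to $X_0$ on the support.

For (2), note that $O_M$ is a uniformly bounded set of matrices on the support. There is therefore an $N'$, independent of $\lambda$, such that
$$\phi(\theta,(1+a)b,c)=\psi(\lambda\,\eta_0ab)\,\phi(\theta,b,c)\qquad\text{for }a\in\lambda^{-1}\varpi^{N'}O_M.$$
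The column $b_0$ is cyclic for $\theta_0$. So is the row $\eta_0$, since $\mathcal O_n$ is stable under $\w$. Hence the largest value of $|\lambda\eta_0ab|$ is of order $|\lambda|$, and the character on the right is nontrivial. The integral over this small subgroup of $1+\varpi^rO_M$ vanishes, which gives (2).

For (3), the bases needed to form the nonzero slices can be chosen in a compact set, up to scalars. The slices then have the form \eqref{packet} for $n-1$, with the same $\lambda$, with bounded $N$, and with centres in a compact subset of $\mathcal O_{n-1}(F_v)$. The claim follows by induction.

\emph{Nonvanishing.} Over the regular points $X$, the variety $\mathcal M_n$ is a vector bundle. The points of this bundle with $F_v[\theta]\simeq K_v$ form a nonempty $v$-adic open set. One of them, $(X_0,Y_0)$, therefore lies in $\mathcal O_n$. Take for $\phi_0$ the characteristic function of $\varpi^N\Lambda$.

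If $\phi(g\lambda X_0)\neq0$, then $g=1+O(\lambda^{-1}\varpi^N)$, because $B(gX_0)=gB(X_0)$. Since $Y_0$ is conormal to the orbit, we get $\lambda^2(gX_0-X_0)\cdot Y_0=O(\varpi^{2N})$. Choose $N$ large, and then $|\lambda|$ large. The integrand of $O_\phi(R_{\lambda X_0})$ is then constant on its support, so the integral is nonzero.
\end{proof}

\section{Classicality of the base change series}\label{classicality}

In this section we prove the following statement.

\begin{theo}\label{bc}
Suppose that $\pi_K$ is cuspidal automorphic for every finite totally real extension $K/F$. Then $\pi$ has a base change to every finite extension of $F$.
\end{theo}

We show the following assertion by induction on $n$. It is clear for $n=1$.
\begin{itemize}
\item[$(B_n)$] For every extension $K/F$ of degree at most $n$, there is a base change equal to $\pi_K$ outside $S$. Its conductor above $S$ is bounded independently of $K$.
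\end{itemize}
From now on, assume $(B_{n-1})$.

\subsection{Automatic functional equations}

\begin{prop}\label{auto}
If $r$ is large enough, the following identities hold for $r$-admissible functions.
\begin{enumerate}
\item $\Theta_Q(\w\phi)=\Theta_Q(\phi)$ if $\deg Q<n$, or if $\deg Q=n$ and all the roots of $Q$ are totally real.
\item $\Theta_j(\FF\phi)=\Theta_j(\phi)$ for all $j\leq n$.
\end{enumerate}
\end{prop}

\begin{proof}
In (1), both sides vanish unless $Q$ is separable. Put $K=F[x]/Q$. Each field factor of $K$ carries a base change, with bounded conductor above $S$. Let $\Pi$ be their product.

Let $u$ lie above $S$. The representations $\Pi_u$ and $\pi'_{K,u}$ have the same central character. Their twists by a character $\chi$ therefore have the same $\gamma$-factor as soon as the conductor of $\chi$ is large in terms of theirs (\cite[Proposition 3.8]{J-L}). By admissibility, $\xi_\phi$ has compact support in $K_u^\times$, and its Mellin transform vanishes at the characters trivial on $1+\varpi^rO_{K_u}$. On compactly supported functions, the action of $\w$ in the Kirillov model is given by the $\gamma$-factors.

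So, for $r$ large independently of $Q$, the function $\xi_\phi$ lies in the Kirillov model of $\Pi$, and $\w\xi_\phi$ is the same for $\Pi$ as for $\pi'_K$. Since $\Pi$ is cuspidal, $U(\w\xi_\phi)=U(\xi_\phi)$. This is (1), by Proposition \ref{weil}.

We prove (2) by induction on $j$, the case $j=0$ being trivial. The functions $\Phi_b$ of Proposition \ref{descent} are admissible. By induction and (1),
$$\Theta_{j-1}(\FF\w\Phi_b)=\Theta_{j-1}(\w\Phi_b)=\Theta_{j-1}(\Phi_b).$$
Integrating over $b$ and summing over $t$ gives the result.
\end{proof}

\begin{rema}
The identity (2) in degree $n$ uses only fields of degree less than $n$. This is the gain that drives the induction.
\end{rema}

\subsection{Continuation beyond the totally real locus}

Let $v$ be real. In each $\Herm(V)$, let $P$ be the closed convex cone of those $\theta$ for which $h\theta$ is positive semidefinite. It is self-dual for the trace pairing. An interior point of $P$ is self-adjoint for a definite form, so every element of $P$ has real eigenvalues. Let $\mathcal H_v$ be the space of $\phi\in\Sch(\XX_{n,v})$ such that $\FF\phi$ is supported where $\theta\in-P$. It is stable under $\w$.

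\begin{prop}\label{spread}
Let $r$ be as in Proposition \ref{auto}. Let $\phi=\otimes\phi_v$, with $\phi_v\in\mathcal H_v$ for $v$ real and $\phi_v$ $r$-admissible for $v\in S$. Then $\Theta_Q(\w\phi)=\Theta_Q(\phi)$ for every monic $Q\in F[x]$ of degree $n$.
\end{prop}

\begin{proof}
Only polynomials with totally real roots contribute to $\Theta_n(\FF\phi)$ and $\Theta_n(\w\FF\phi)$. By Proposition \ref{auto},
$$\Theta_n(\phi)=\Theta_n(\FF\phi)=\Theta_n(\w\FF\phi)=\Theta_n(\FF\w\phi)=\Theta_n(\w\phi).$$
Choose a finite place $v\notin S$. Multiply $\phi_v$ by the characteristic function of the set of $\theta$ whose characteristic polynomial lies in a compact open neighbourhood of $Q$. This operation commutes with $\w$. As the neighbourhood shrinks, Lemma \ref{conv} and dominated convergence leave only the terms with denominator $Q$.
\end{proof}

We must check that $\mathcal H_v$ supplies enough vectors when $Q$ has complex roots.

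\begin{prop}\label{hardy}
Let $v$ be real, and let $Q\in F_v[x]$ be monic and separable of degree $n$. There are a nonzero vector $\xi_v$ of $\pi'_{K,v}$ and a nonempty open set $\mathcal U_v\subset\SL_2(K_v)$ such that $\mathcal U_v\,\xi_v$ lies in the closure of $\{\xi_\phi:\phi\in\mathcal H_v\}$.
\end{prop}

\begin{proof}
Let $\mathcal H_Q$ be the closure of the image of $\mathcal H_v$ in $\Sch(Z_Q)$. Let $a$ be a real number with $Q(a)\neq0$, and let $t,\varepsilon>0$. Put
$$m_\varepsilon(\theta,b)=\exp\Bigl(2\pi i\,t\,(hb)^*\bigl(h(a-\theta)-i\varepsilon\bigr)^{-1}hb\Bigr).$$
If $\theta$ lies in the tube $\Herm(V)+iP$, the matrix being inverted has imaginary part at most $-\varepsilon$. Its inverse is then bounded and has positive imaginary part. So $m_\varepsilon$ is holomorphic in $\theta$ and bounded by $1$ on the tube, and its derivatives have polynomial growth. By the Paley--Wiener theorem for tubes, multiplication by $m_\varepsilon$ preserves $\mathcal H_v$.

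On $Z_Q$, the inverse of the hermitian matrix $h(a-\theta)$ is polynomial in $\theta$, and subtracting $i\varepsilon$ can only decrease the norm of the inverse. Hence, as $\varepsilon\to0$, the function $m_\varepsilon\phi$ tends to $n\bigl(t(a-\vartheta)^{-1}\bigr)\phi$ in $\Sch(Z_Q)$.

Choose distinct real numbers $a_1,\dots,a_n$ that are not roots of $Q$. The elements $(a_j-\vartheta)^{-1}$ form a basis of $K_v$. So $\mathcal H_Q$ is stable under $n(y)$ for $y$ in an open cone of $K_v$. It is also stable under $\w$. The products $n(y_1)\w n(y_2)\w n(y_3)$, with $y_1,y_2,y_3$ in this cone, contain a nonempty open set $\mathcal U_v$.

It remains to find $\phi\in\mathcal H_v$ with $\xi_\phi\neq0$. Let $X_0=(\theta_0,b_0)\in Z_Q$ be regular, and consider the invariant function $G(X)=\sum_jR_X(a_j)$. Its derivative in $\theta$ at $X_0$ is
$$\tau\mapsto\sum_j\langle\tau b_j,b_j\rangle,\qquad b_j=(a_j-\theta_0)^{-1}b_0.$$
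The $b_j$ form a basis of $V$, so the gradient $\nabla_\theta G$ lies in the interior of $P$.

Take a smooth $\phi_0$ with small support around $X_0$ and $O_{\phi_0}(R_{X_0})\neq0$, and put $\phi_\lambda=e^{2\pi i\lambda G}\phi_0$ for $\lambda>0$. Since $G$ is invariant, $|O_{\phi_\lambda}(R_{X_0})|$ does not depend on $\lambda$. Let $\chi$ be smooth with compact support in the interior of $-P$, and equal to $1$ near the values of $-\nabla_\theta G$ on the support of $\phi_0$. Integration by parts shows that $(1-\chi(\theta/\lambda))\FF\phi_\lambda$ tends to $0$ in the Schwartz space as $\lambda\to\infty$. For large $\lambda$, the function $\FF^{-1}(\chi(\theta/\lambda)\FF\phi_\lambda)\in\mathcal H_v$ therefore has a nonzero orbital integral.
\end{proof}

\subsection{End of the proof}

Fix $r$ as in Proposition \ref{auto}. For each $v\in S$, and each of the finitely many étale $F_v$-algebras of degree $n$, choose a function $\phi_v$ and a denominator $Q_v$ as in Proposition \ref{exist}. Orbital integrals are locally constant, so $\xi_{\phi_v}\neq0$ for all $Q$ close to $Q_v$.

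These vectors are fixed by a principal congruence subgroup whose level is bounded independently of $Q$. Indeed, $\phi_v$ and $\w\phi_v$ are locally constant with compact support. They are therefore fixed by $n(a)$ and by $(b,c)\mapsto((1+a)b,c)$ for all $a$ in a uniformly small ideal.

Let $K/F$ be any extension of degree $n$. By weak approximation, it has a generator whose minimal polynomial $Q$ is close to the appropriate $Q_v$ for each $v\in S$. Let $\xi_S$ be the product of the resulting vectors. Let $\xi_\infty$ and $\mathcal U$ be the products of the vectors and open sets of Proposition \ref{hardy}.

At the other finite places, $\phi_v\mapsto\xi_{\phi_v}$ is surjective. Propositions \ref{weil} and \ref{spread}, and the continuity of $U$, show that the hypothesis of Proposition \ref{converse} is satisfied. That proposition gives $(B_n)$, and Theorem \ref{bc} is proved. \qed

\section{Critical values}\label{values}

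\subsection{An induction theorem with signs}

In this subsection $F$ may be any number field. A virtual Artin representation is \emph{balanced} if its character vanishes at $1$ and at every complex conjugation. Let $I_F$ be the group generated by the elements
$$\Ind_K^F(\chi-\chi'),$$
where $K/F$ is finite, and $\chi$ and $\chi'$ are characters of finite order with the same signs at the real places of $K$. Its elements are balanced, and $\Ind_K^FI_K\subset I_F$. By Brauer's theorem and the projection formula, $I_F$ is an ideal.

We use Deligne's form of Brauer's theorem (\cite[Proposition 1.5]{De1}): a virtual representation of dimension $0$ of a finite group is an integral combination of elements $\Ind_H(\chi-1)$, with $H$ elementary and $\chi$ a character of $H$.

\begin{prop}\label{brauer}
Every balanced virtual representation lies in $I_F$.
\end{prop}

\begin{proof}
We write $\equiv$ for congruence modulo $I_F$. For each real place $\sigma$, choose a quadratic character $\eta_\sigma$ that is odd at $\sigma$ only.

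\emph{Characters.} Let $\eta\neq\eta'$ be quadratic characters that are never odd at the same place, and let $K$ be the field cut out by $\eta\eta'$. Then $\eta|_K$ is totally even, and
$$1+\eta\eta'-\eta-\eta'=\Ind_K^F(1-\eta|_K)\equiv0.$$
It follows that every character $\chi$ satisfies $\chi\equiv1+\sum(\eta_\sigma-1)$, the sum being over the places where $\chi$ is odd. A combination of $1$ and the $\eta_\sigma$ is balanced only if it is zero. This proves the proposition for combinations of characters.

\emph{Quadratic induction.} Let $K/F$ be quadratic and $\chi$ a character of $K$. We show that $\Ind_K^F\chi$ is congruent to a combination of characters. By the first step, applied to $K$, we may assume that $\chi=1$ or $\chi=\eta_u$ for a real place $u$ of $K$. The first case is clear. In the second, the image of $\Ind_K^F\eta_u$ is the dihedral group of order $8$, and no complex conjugation acts as $-1$. This representation is also induced from a character $\chi'$ of the cyclic subgroup of order $4$, which corresponds to a quadratic extension $K'$. A complex conjugation that lands in this subgroup is trivial. So $\chi'$ is totally even, and $\Ind_K^F\eta_u\equiv\Ind_{K'}^F1$.

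\emph{The general case.} Let $\rho$ be balanced and factor through a finite group $G$. Write $1=\sum n_i\Ind_{H_i}^G\chi_i$ with $H_i$ elementary. Then $\rho=\sum n_i\Ind_{H_i}^G(\chi_i\otimes\rho|_{H_i})$, and each $\chi_i\otimes\rho|_{H_i}$ is balanced. We may therefore assume that $G=G_1\times G_2$, with $G_1$ of odd order and $G_2$ a $2$-group.

For a representation $\rho_1$ of $G_1$, Deligne's theorem gives $\rho_1\equiv\dim\rho_1$, since characters of odd order are totally even. An irreducible representation of $G_2$ is obtained from a character by successive quadratic inductions. As $I_F$ is an ideal, $\rho$ is congruent to a combination of characters. That combination is balanced, and the first step applies.
\end{proof}

\subsection{Proof of the main theorem}

Let $F'$ be as in Proposition \ref{real}. Call a finite extension $K/F$ \emph{good} if it contains a field $F_0$ with $F\subset F_0\subset F'$ and $F'/F_0$ solvable. By Theorem \ref{bc}, applied over $F_0$, the representation $\pi$ has a base change $\Pi$ to every good $K$.

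For a character $\chi$ of $K$ of finite order, the functions $L(s,f\otimes\Ind_K^F\chi)$ and $L(s-\frac{k-1}2,\Pi\otimes\chi)$ differ by finitely many Euler factors. For $\operatorname{Re}s\geq k/2$ these factors are finite and nonzero, since the local representations are generic and unitary. Their values at integers are equivariant. The second function is entire, and it does not vanish for $\operatorname{Re}s\geq(k+1)/2$ (\cite{J-S}).

Apply Brauer's theorem to a finite Galois extension that contains $F'$ and trivialises $\rho$. The fixed fields of its elementary subgroups are good. Hence $L(s,f\otimes\rho)$ is meromorphic, and it is finite and nonzero at every integer $m>k/2$.

The representation $\Pi$ is cohomological up to a twist, and has the same critical integers as $f$. We use Hida's algebraicity theorem for $\GL_2$ over an arbitrary number field (\cite{Hi}; see also \cite[Theorem 1.1]{Ra}). For $m$ critical, it gives nonzero numbers $\Omega(f,K,m,\epsilon)$, indexed by the vectors of signs at the real places of $K$, such that
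\begin{equation}\label{hida}
\frac{L(m,f\otimes\Ind_K^F\chi)}{\g(\chi)\,\Omega(f,K,m,\chi_\infty)}\quad\text{is equivariant in }(f,\chi).
\end{equation}
That theorem gives no relation between the periods of different fields.

Fix a critical $m>k/2$ and $\alpha\in\operatorname{Aut}(\C)$. For a virtual Artin representation $\rho$, put
$$A(f,\rho)=\frac{L(m,f\otimes\rho)}{\g(\det\rho)},\qquad c_\alpha(\rho)=\frac{\alpha(A(f,\rho))}{A({}^\alpha f,{}^\alpha\rho)}.$$
Over any number field, $\alpha(\g(\chi))/\g({}^\alpha\chi)$ is the value of ${}^\alpha\chi$ at an element of $\widehat{\mathbb Z}^\times$ that depends only on $\alpha$. In particular, $c_\alpha$ is a homomorphism. Moreover, the determinant of $\Ind_K^F(\chi-\chi')$ is the restriction of $\chi/\chi'$ to $\A^\times$. If $K$ is good and $\chi_\infty=\chi'_\infty$, the periods in \eqref{hida} cancel, and we obtain
$$c_\alpha(\Ind_K^F(\chi-\chi'))=1.$$

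By Brauer's theorem for $\operatorname{Gal}(F'/F)$, a balanced virtual representation is a combination of inductions of balanced virtual representations of fields $F_0$ as above. Every extension of such a field is good. By Proposition \ref{brauer}, $c_\alpha$ is thus trivial on all balanced virtual representations.

Finally, let $\rho$ and the $\epsilon_j$ be as in the theorem. Choose characters $\chi_j$ of $F$ with signs $\epsilon_j$. Then $\rho-\sum\chi_j$ is balanced, so $c_\alpha(\rho)=\prod_jc_\alpha(\chi_j)$. Shimura's theorem for the $\chi_j$ now gives the equivariance, and hence the algebraicity. \qed

\begin{rema}
The theorem holds for every choice of the $\epsilon_j$. It therefore contains the factorisation of the periods $u(f,\epsilon)$ into one factor for each real place, which was proved by Yoshida (\cite{Yo}).
\end{rema}

\subsection{The central point}

Suppose now that $F=\Q$, so that every number field is good.

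\begin{prop}\label{centre}
Let $k\geq2$ be even, and let $L/K_0$ be a Galois extension of number fields in which no real place becomes complex. Suppose that $L(k/2,f\otimes\Ind_L^\Q1)\neq0$. Let $\tau$ be a virtual representation of $\operatorname{Gal}(L/K_0)$, and put $\rho=\Ind_{K_0}^\Q\tau$. Then $L(s,f\otimes\rho)$ is finite and nonzero at $k/2$. If $\dim\tau=0$, then $L(k/2,f\otimes\rho)/\g(\det\rho)$ is equivariant.
\end{prop}

\begin{proof}
Let $H$ be an elementary subgroup. Its irreducible representations are monomial, so the corresponding twists of $f$ are holomorphic at $k/2$. Their product, with multiplicities, is $L(s,f\otimes\Ind_L^\Q1)$. Hence none of them vanishes at $k/2$. This applies in particular to the characters of $H$, and Brauer's theorem gives the first assertion.

For the second, write $\tau=\sum n_i\Ind_{H_i}(\chi_i-1)$ with $H_i$ elementary. The $\chi_i$ are totally even, by the hypothesis on $L/K_0$. The periods in \eqref{hida} therefore cancel as before.
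\end{proof}

\begin{proof}[Proof of the corollary]
Let $f$ be the newform of $E$. Let $K_0$ be the given imaginary abelian field, or $\Q$ in the totally real case, and put $e=[L:K_0]$. The function $L(E/L,s)$ is holomorphic at $1$ by Theorem \ref{bc}. If it vanishes there, there is nothing to prove.

Otherwise, apply Proposition \ref{centre} to $\tau=\Ind_L^{K_0}1-e$. Then $\det\rho$ is the character of $\Q(\sqrt{d_L/d_{K_0}^e})$, and $d_L/d_{K_0}^e$ is positive. It follows that
$$\frac{\sqrt{|d_L|}\;L(E/L,1)}{\bigl(\sqrt{|d_{K_0}|}\;L(E/K_0,1)\bigr)^e}\in\Q.$$
The signature of $L$ is $e$ times that of $K_0$, so we are reduced to $L=K_0$. In that case $L(E/K_0,1)$ is a product of twists by Dirichlet characters. Exactly $r_2$ of these are odd, and the product of their Gauss sums is $i^{r_2}\sqrt{|d_{K_0}|}$. The result follows from Shimura's theorem, whose periods $2\pi i\,u(f,\mp1)$ are rational multiples of $\Omega_\pm$.
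\end{proof}

\end{document}
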